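\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}{Observation}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{{\bf Degree-balanced decompositions \\ of regular graphs of large degree}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if $d$ is sufficiently large, then every $d$-regular graph, of any order $n$, has a spanning subgraph in which each of the degrees $0,\dots,d$ occurs $\frac{n}{d+1}$ times, up to an error of at most $1+d^{-1/100}$. The constant $1$ is best possible. Together with a theorem of Cao, Tang, and Wu, this confirms the conjecture of Alon and Wei on regular graphs for all but finitely many graphs. For $n\ge d^{3/2}\log^{121}d$, every frequency can be made the floor or the ceiling of $\frac{n}{d+1}$, unless parity forbids it.
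\end{abstract}

\medskip
{\noindent\small \textbf{Keywords:} irregular subgraph, Alon--Wei conjecture, degree-balanced decomposition.}

\section{Introduction}

All graphs in this paper are finite and simple. For a graph $H$ and an integer $k\ge0$, let $m(H,k)$ count the vertices whose degree in $H$ is $k$.

A spanning subgraph of a $d$-regular graph has $d+1$ available degrees. Alon and Wei~\cite{AW} conjectured that all of them can be used almost equally often.

\begin{conjecture}[Alon \& Wei~\cite{AW}]\label{conj:AW}
If $G$ is a $d$-regular graph of order $n$, then some spanning subgraph $H$ of $G$ satisfies
$$\left|m(H,k)-\frac{n}{d+1}\right|\le 2\qquad\text{for all }0\le k\le d.$$
\end{conjecture}

Much of the work on this problem starts from a random subgraph introduced by Frieze, Gould, Karo\'nski, and Pfender~\cite{FGKP}: the vertices receive independent uniform numbers from $[0,1]$, and an edge is kept if the numbers at its ends sum to more than $1$. Alon and Wei used it to obtain $m(H,k)=(1+o(1))\frac{n}{d+1}$ for $d=o((n/\log n)^{1/3})$, and Fox, Luo, and Pham~\cite{FLP} reached $d=o(n/\log^{12}n)$; see also~\cite{HHW}. By modifying this subgraph, Montgomery, Pokrovskiy, and Sudakov~\cite{MPS} proved the asymptotic statement in the whole range $d=o(n)$. Ma and Xie~\cite{MX} showed by local adjustments that Conjecture~\ref{conj:AW} holds with $2d^2$ in place of $2$, and they verified it for $d=3$. The cubic case was settled independently, in a sharp form, by Lu\v{z}ar, Przyby{\l}o, and Sot\'ak.

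\begin{theorem}[Lu\v{z}ar, Przyby{\l}o \& Sot\'ak~\cite{LPS}]\label{thm:LPS}
Apart from $K_4$, $K_{3,3}$, and $3K_4$, each cubic graph of order $n$ has a spanning subgraph $H$ with $m(H,k)\in\{\lfloor n/4\rfloor,\lceil n/4\rceil\}$ for $0\le k\le 3$.
\end{theorem}

More recently, the conjecture was confirmed for graphs whose order is much larger than their degree.

\begin{theorem}[Cao, Tang \& Wu~\cite{CTW}]\label{thm:CTW}
Let $\varepsilon>0$, let $n\ge n_0(\varepsilon)$, and let $2\le d\le n^{1/12-\varepsilon}$. Then each $d$-regular graph of order $n$ has a spanning subgraph $H$ with $|m(H,k)-\frac n{d+1}|\le1$ for $0\le k\le d$.
\end{theorem}

In fact, they realize every frequency vector within these bounds that has the correct sum and parity.

The problem is closely related to the irregularity strength of graphs, where all weighted degrees are to be made distinct by small positive integer edge weights. The corresponding conjecture of Faudree and Lehel was confirmed asymptotically by Przyby{\l}o and Wei~\cite{PW}, and a proof is given in a recent preprint of Deng~\cite{Deng}. To our knowledge, however, Conjecture~\ref{conj:AW} was not known to hold with any absolute constant in place of $2$.

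In this paper, we prove Conjecture~\ref{conj:AW} for all large $d$, with no assumption on $n$ and with the asymptotically optimal constant.

\begin{theorem}\label{thm:main}
There is $d_0$ such that each $d$-regular graph of order $n$ with $d\ge d_0$ has a spanning subgraph $H$ satisfying
$$\left|m(H,k)-\frac{n}{d+1}\right|\le 1+d^{-1/100}\qquad\text{for all }0\le k\le d.$$
\end{theorem}

No bound below $1$ is possible, since a spanning subgraph of $K_{d+1}$ cannot have both a vertex of degree $0$ and a vertex of degree $d$. Theorems~\ref{thm:CTW} and~\ref{thm:main} together cover all but finitely many regular graphs; we do not settle the remaining ones.

If $n$ is slightly larger than $d^{3/2}$, then we can prescribe the frequencies exactly. This gives the analogue of Theorem~\ref{thm:LPS} for large degrees.

\begin{theorem}\label{thm:exact}
Let $d$ be sufficiently large and let $G$ be a $d$-regular graph of order $n\ge d^{3/2}\log^{121}d$. Let $n_0,\dots,n_d$ be integers with sum $n$ such that $\sum_k kn_k$ is even and
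$$\Big|\sum_{j<k}n_j-\frac{kn}{d+1}\Big|\le\frac{n}{(d+1)\log^{47}d}\qquad\text{for all }1\le k\le d.$$
Then $G$ has a spanning subgraph $H$ with $m(H,k)=n_k$ for all $k$. In particular, unless $\frac n{d+1}$ and $\lceil\frac d2\rceil$ are both odd integers, one can achieve
$$m(H,k)\in\left\{\left\lfloor\frac n{d+1}\right\rfloor,\left\lceil\frac n{d+1}\right\rceil\right\}\qquad\text{for all }0\le k\le d.$$
\end{theorem}

The exception is forced by the Handshaking Lemma. In terms of $n$, the theorem extends the range $d\le n^{1/12-\varepsilon}$ of Theorem~\ref{thm:CTW} to $d\le n^{2/3-\varepsilon}$.

The main difficulty is that it is easy to move degrees towards $d/2$, but hard to move them away from it. We therefore look for a subgraph with slightly too many small degrees and slightly too many large ones. We obtain it from a variant of the random subgraph of~\cite{FGKP} that is built in rounds. Adjacent vertices of one round are treated alike, which creates the surplus, and every round is balanced, which keeps the fluctuations small.

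The subsequent corrections use several known ideas. We work with cumulative frequencies as in~\cite{MX}, and in sparse graphs we switch vertex-disjoint edges as in~\cite{CTW}. In dense graphs we transfer all errors to a small set of vertices, as in~\cite{PW,MPS,Deng}. We then separate the degrees in that set by means of degree-constrained subgraphs, which were applied to this problem in~\cite{AW}.

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:exact}}

We begin with notation and tools. Throughout, $G$ is a $d$-regular graph with a vertex set $V$ of size $n$, and $d$ is sufficiently large. Neighbors and neighborhoods $N(\cdot)$ always refer to $G$. Asymptotic notation refers to $d\to\infty$ and is uniform in $G$. We write $x=y\pm z$ for $|x-y|\le z$ and $x_+$ for $\max\{x,0\}$, and we set
$$\mu=\frac n{d+1},\qquad L=\lceil\log^2d\rceil,\qquad W=L^5\sqrt d,\qquad K=\lfloor d/2-W\rfloor.$$

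Let $H$ be a spanning subgraph of $G$, and let $\overline H$ be its complement in $G$. A \emph{$k$-vertex} is a vertex of degree $k$ in $H$, and $M(H,k)=\sum_{j<k}m(H,j)$. We say that $H$ is \emph{spread at $v$} if, for every interval $I\subseteq[0,d]$, the number of $u\in N(v)$ with $d_H(u)\in I$ is $|I|\pm W$, where $|I|$ is the length of $I$. As $d_{\overline H}(v)=d-d_H(v)$, we have the following symmetry.

\begin{observation}\label{obs:compl}
$M(\overline H,k)-k\mu=-\big(M(H,d+1-k)-(d+1-k)\mu\big)$ for $0\le k\le d+1$.
\end{observation}

A quantity is \emph{negligible} if it is $d^{-\omega(1)}$, and an event is \emph{very likely} if it fails with negligible probability. We use the inequalities of Chernoff and Azuma--Hoeffding (see~\cite{JLR}). In particular, a hypergeometric variable, or a sum of independent indicators, with mean $x$ is very likely $x\pm L\sqrt{x+1}$. We also use the integrality of network flows and the following special case of a theorem on degree-constrained subgraphs.

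\begin{theorem}[Addario-Berry, Dalal \& Reed~\cite{ADR}]\label{thm:ADR}
Let $F$ be a graph and, for each vertex $v$, let $a_v,b_v$ be integers with $\frac13d_F(v)\le a_v\le\frac12d_F(v)\le b_v\le\frac23d_F(v)$. Then $F$ has a spanning subgraph in which the degree of each $v$ belongs to $\{a_v,a_v+1,b_v,b_v+1\}$.
\end{theorem}

\subsection{A subgraph with a surplus}

For $1\le k\le d$, put
$$\Delta_k=L^7\big(k^{1/4}\sqrt\mu+\sqrt k\big)+\mu/d.$$
Note that $\Delta_d\le2\mu/L^{23}$ whenever $\mu\ge L^{60}\sqrt d$.

\begin{lemma}\label{lem:surplus}
Let $\mu\ge d^{1/10}$. There are a spanning subgraph $H$ of $G$ and a set $B\subseteq V$ with $|B|\le\mu/d^3$ such that the following statements hold, both for $H$ and with $\overline H$ in place of $H$:
\begin{enumerate}[(i)]
\item $|M(H,k)-k\mu|\le3d^{1/10}\mu+\Delta_d$ for $1\le k\le d$;
\item $\mu/L^{22}-\Delta_k\le M(H,k)-k\mu\le\mu/L^8+\Delta_k$ for $1\le k\le K$;
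\item $H$ is spread at every vertex outside $B$;
\item if $u,v\notin B$ and $d_H(u)+d_H(v)\le d-W$, then $uv\notin E(H)$;
\item if $\mu\ge L^{60}\sqrt d$, $j\ge0$, and $j+3W\le k<K$, then $G-B$ has a matching of at least $\mu/L^5$ edges between $j$-vertices and $k$-vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct $H$ at random so that $(H,B)$ and $(\overline H,B)$ have the same distribution. It then suffices to show that each statement is very likely for $H$. The proof has four stages.

\bigskip\noindent
{\bf Stage 1: The random process.}\quad
Let $\theta=L^{-10}$ and $s=\lceil\theta\mu\rceil$, and define
$$\ell_i=\frac{d(n-is)}n,\qquad t_i=\frac{d-\ell_i}2,\qquad p_i=\frac s{n-is}.$$
Let $r$ be the last index with $\ell_r\ge d^{1/10}$. Then $r=O(d/\theta)$ and
$$p_i\ell_i=\ell_i-\ell_{i+1}=sd/n=(1+o(1))\theta.$$

Put $U_0=V$. In round $i$, $0\le i<r$, choose a uniformly random sequence of $s$ distinct vertices of $U_i$. Let $R_i$ be their set and let $U_{i+1}=U_i\setminus R_i$. Give each vertex of $R_i$ an independent uniform \emph{key} from $[0,1]$.

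The \emph{cells} of the round are the components of $G[R_i]$ with at most $L$ vertices, and the single vertices of the larger components. The key of a cell is the key of its first vertex in the sequence. Lay the cells along the interval $[0,s]$ in the order of their keys, each occupying a length equal to its size. The vertices of a cell get the type \emph{low} if its midpoint is below $s/2$, and \emph{high} if it is above $s/2$. A cell with midpoint $s/2$ is low if its key is below $1/2$, and high otherwise.

The number $\sigma_i$ of low vertices minus the number of high vertices in $R_i$ satisfies $|\sigma_i|\le L$. Replacing every key $x$ by $1-x$ interchanges low and high. So, given the chosen sequence, the distribution of the types is invariant under this interchange.

After the last round, make the vertices of $R_r=U_r$ all low or all high, according to a fair coin. Order $V$ as it was chosen, with $R_r$ at the end. Let $H$ consist of the edges whose earlier end is high.

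For $v\in V$ and $i\le r$, let $a_i(v)$ be the number of high neighbors of $v$ outside $U_i$, let $\ell_i(v)=|N(v)\cap U_i|$, and let $c_i(v)=a_i(v)+\ell_i(v)$. Thus $v$ has $d-c_i(v)$ low neighbors outside $U_i$. For $v\in R_i$, put $y(v)=a_i(v)$ if $v$ is low, and $y(v)=c_i(v)$ if $v$ is high. Call $v$ \emph{typical} if the following hold:
\begin{itemize}
\item[$(T_1)$] for all $i\le r$, both $a_i(v)$ and $d-c_i(v)$ are $t_i\pm L^2\sqrt{t_i+1}$, and $\ell_i(v)=\ell_i\pm\ell_i/10$;
\item[$(T_2)$] for all $i<r$, the vertex $v$ has at most $L$ neighbors in $R_i$ and lies in no component of $G[R_i]$ with more than $L$ vertices;
\item[$(T_3)$] neither $a_i(v)$ nor $c_i(v)$ takes the same value for more than $L/\theta$ indices $i$;
\item[$(T_4)$] for every $k$, at most $L^2$ neighbors $u\notin U_r$ of $v$ have $y(u)=k$.
\end{itemize}
By $(T_2)$, a typical vertex $v$ has $d_H(v)=y(v)$. We claim that each vertex is very likely typical.

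The variables $\ell_i(v)$, $d-\ell_i(v)$, and $|N(v)\cap R_i|$ are hypergeometric, with means $\ell_i$, $2t_i$, and $o(1)$. So the last part of $(T_1)$ fails with probability $\exp(-\Omega(d^{1/10}))$. Also, very likely the first part of $(T_2)$ holds and $d-\ell_i(v)=2t_i\pm L\sqrt{2t_i+1}$. Given an ordering of $V$ with these properties, $a_i(v)-(d-c_i(v))$ is a sum of independent symmetric terms bounded by $|N(v)\cap R_j|$, $j<i$. The squares of these bounds sum to $O(L^2(t_i+1))$, so Hoeffding's inequality gives $(T_1)$.

Except with probability $d^{L+1}\exp(-\Omega(d^{1/10}))$, all vertices within distance $L$ of $v$ have at most $2\ell_i$ neighbors in $U_i$. In that case $v$ lies in at most $(2e\ell_i)^L$ connected sets of $L+1$ vertices of $G[U_i]$. Each of them is contained in $R_i$ with probability at most $p_i^{L+1}$. As $(2e\ell_ip_i)^L$ is negligible, $(T_2)$ follows.

If $\ell_i(v)=\ell_i\pm\ell_i/10$, then, given the earlier rounds, $R_i$ contains a high neighbor of $v$ with probability at least $\theta/4$, and likewise a low one. This gives $(T_3)$.

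Let $p(u)=p_i$ for the last $i<r$ with $u\in U_i$. Since $p_i$ increases with $i$, a vertex $u$ satisfying $(T_3)$ has, for every $k$,
\begin{equation}\label{eq:stay}
\sum_{i<r}p_i\,\one[u\in U_i,\ a_i(u)=k]\le Lp(u)/\theta,
\end{equation}
and the same holds for $c_i$. If $v$ satisfies $(T_1)$, then its $j$-th last neighbor $u$ has $p(u)\le2\theta/j$, because $\ell_i(v)\ge j$ as long as $u\in U_i$. Write $\E_i$ for the expectation given the rounds before round $i$, and let $X_i$ be the minimum of $L$ and the number of $u\in N(v)\cap R_i$ with $y(u)=k$. By~\eqref{eq:stay}, very likely $\sum_{i<r}\E_iX_i=O(L\log d)=o(L^2)$. As $e^x\le1+2x$ on $[0,1]$, the sequence $\exp\big(\sum_{j<i}(X_j-2\E_jX_j)/L\big)$ is a supermartingale. By Markov's inequality, very likely $\sum_{i<r}X_i\le L^2$. Together with $(T_2)$, this gives $(T_4)$ and proves the claim.

Let $B$ consist of the vertices that are not typical and all their neighbors. By Markov's inequality, very likely $|B|\le\mu/d^{30}$.

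Let $w=L^2\sqrt d$. A typical vertex of $R_i$ has degree $t_i\pm w$ in $H$ if it is low, and $d-t_i\pm w$ if it is high. A vertex $v\notin B$ has only typical neighbors. For each $i$, it has $t_i\pm w$ neighbors of each type outside $U_i$, and it has at most $w$ neighbors in $U_r$. Since $w=o(W)$, statement $(iii)$ follows. If $uv\in E(H)$ has typical ends and $u\in R_i$ is the earlier one, then $d_H(u)+d_H(v)\ge c_i(u)+a_i(v)\ge d-2w$. This proves $(iv)$.

\bigskip\noindent
{\bf Stage 2: The drift.}\quad
Fix $k$ with $1\le k\le d/2+1$. For $v\in U_i$, let $\varphi_i(v)$ be the proportion of the integers in $[a_i(v),c_i(v)]$ that are smaller than $k$. For $v\notin U_i$, let $\varphi_i(v)=\one[y(v)<k]$. For $X\subseteq V$, put
$$\Phi^k_i(X)=\sum_{v\in X}\varphi_i(v),\qquad\text{so that}\qquad\Phi_0^k(V)=k\mu.$$

We estimate $\delta_i(v)=\E_i\varphi_{i+1}(v)-\varphi_i(v)$ for a vertex $v$ satisfying $(T_1)$ at the index $i$. It is zero unless $v\in U_i$ and both
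$$\alpha=k-a_i(v)\qquad\text{and}\qquad\beta=c_i(v)+1-k$$
are positive, so assume this. Let $\ell=\ell_i(v)=\alpha+\beta-1$ and $J=|(N(v)\cup\{v\})\cap R_i|$.

If $v\in R_i$, then $\varphi_{i+1}(v)-\frac12$ equals $\frac12$ or $-\frac12$ with equal probabilities. If $v\notin R_i$ and $h$ of its $J$ neighbors in $R_i$ are high, then
$$\varphi_{i+1}(v)-\frac12=\frac{(\ell+1)(\varphi_i(v)-\frac12)+(\frac J2-h)+(h-\alpha)_+-(J-h-\beta)_+}{\ell+1-J}.$$
Given $R_i$, the term $\frac J2-h$ has mean zero. Given $J$, the event $v\notin R_i$ has probability $\frac{\ell+1-J}{\ell+1}$, and the event $J=\ell+1$ has negligible probability. Hence, up to a negligible error,
\begin{equation}\label{eq:drift}
\delta_i(v)=\frac1{\ell+1}\sum_{j\le\ell}\Prob(J=j)\,\E\big[(h-\alpha)_+-(j-h-\beta)_+\ \big|\ J=j,\ v\notin R_i\big],
\end{equation}
where everything is conditioned on the earlier rounds.

We have $(h-\alpha)_+\le\binom J{\alpha+1}$ and $\E_i\binom J{\alpha+1}\le\binom{\ell+1}{\alpha+1}p_i^{\alpha+1}\le(\ell+1)p_i(2\theta)^\alpha$. So the positive term in~\eqref{eq:drift} contributes at most $p_i(2\theta)^\alpha$. Similarly, the negative term contributes at most $p_i(2\theta)^\beta$ in absolute value. Moreover,
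$$\sum_{v\in V}p(v)\le s\Big(1+\sum_{i<r}p_i\Big)\le s\Big(1+\log\frac n{|U_r|}\Big)=O(\theta\mu\log d).$$
Summed over all vertices and rounds, the negligible errors and the vertices of $B$ contribute at most $\mu/d^2$. Applying~\eqref{eq:stay} for each value of $\alpha$ and $\beta$, we obtain
\begin{equation}\label{eq:total}
\sum_{i<r}\sum_{v\in V}|\delta_i(v)|=O(L\theta\mu\log d)=o(\mu/L^8).
\end{equation}

Suppose now that $k\le K$. Then $\beta\ge L$, so the negative term in~\eqref{eq:drift} is negligible. If $\alpha=1$, then the summand $j=3$ contributes $\Omega(\theta^3/\ell)=\Omega(\theta^2p_i)$. Indeed, $\Prob(J=3)=(1+o(1))(p_i\ell)^3/6$, and at least two of three chosen neighbors are high with probability $\frac12$. Let $Q_i$ be the number of low vertices $v\in R_i$ with $y(v)=k-1$. Since $\E_iQ_i=\frac{p_i}2|\{v\in U_i:a_i(v)=k-1\}|$, we get
\begin{equation}\label{eq:gain}
\sum_{i<r}\sum_{v\in V}\delta_i(v)\ge L^{-21}\sum_{i<r}\E_iQ_i-\mu/d^2\qquad\text{for }k\le K.
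\end{equation}

\bigskip\noindent
{\bf Stage 3: The fluctuations.}\quad
Let $Y_i$ stand for $Q_i$ or for $\Phi^k_{i+1}(X)-\Phi^k_i(X)$. Its \emph{fluctuation} over a set of rounds is the sum of $Y_i-\E_iY_i$ over these rounds. We show that the following are very likely:
\begin{itemize}
\item[$(F_1)$] for $Y_i=Q_i$, and for $X=V$, the fluctuation over all rounds is $o(\Delta_k)$;
\item[$(F_2)$] for a given $i_0$ with $t_{i_0}\ge k-2W$ and a set $X$ determined by the rounds before $i_0$, the fluctuation over the rounds $i\ge i_0$ is $o(\Delta_d)$.
\end{itemize}

The outcome of a round is a sequence of $s$ pairs (vertex, key). Suppose that $Y_i$ is $\lambda_i$-Lipschitz with respect to the Hamming distance on such sequences. Exposing the pairs one at a time gives a martingale with increments at most $2\lambda_i$, since the continuations of two choices of a vertex can be coupled by transposing these two vertices. The fluctuation is then very likely
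\begin{equation}\label{eq:azuma}
O\Big(\big(Ls\textstyle\sum_i\lambda_i^2\big)^{1/2}\Big).
\end{equation}

Consider two outcomes that have the same cells with the same keys, except for cells covering at most $x$ vertices in each, where $x\ge L$. Every common cell moves by at most $x$ along $[0,s]$, so it can change its type only if its midpoint is within $x$ of $s/2$. Hence the two sets $R_i$, with their types, differ in $O(x)$ vertices.

Suppose first that $n>d^{20}$, and let two outcomes differ in $j$ pairs. Apart from the vertices in these pairs, a vertex can lie in a non-common cell only if, in one of the outcomes, its component has at most $L$ vertices and contains or is adjacent to a vertex of these pairs. So $x=O(jdL)$. Each vertex influences at most $d+1$ terms of $Y_i$, whence $\lambda_i=O(d^2L)$. The bound~\eqref{eq:azuma} is then $O(d^3\sqrt n)=o(\mu/d)$, as required.

Now let $n\le d^{20}$. Very likely all vertices are typical, so we may stop at the first index at which some vertex violates $(T_1)$. In any earlier round, let $\Gamma$ be the set of outcomes for which all vertices satisfy $(T_2)$ in this round. As in Stage~1, the outcome very likely lies in $\Gamma$, given the earlier rounds. If two outcomes in $\Gamma$ differ in $j$ pairs, then $x\le2jL$, because the non-common cells are covered by the components containing these pairs.

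The definition of $Y_i$ makes sense for any typed subset of $U_i$ in place of $R_i$. We can pass between the two typed sets by $O(jL)$ deletions followed by $O(jL)$ insertions, and no vertex has more than $L$ chosen neighbors on the way. So if one such insertion changes $Y_i$ by at most $\rho_i$, then $Y_i$ is $\lambda_i$-Lipschitz on $\Gamma$ with $\lambda_i=O(L\rho_i)$. The function
$$\omega\mapsto\inf_{\omega'\in\Gamma}\big(Y_i(\omega')+\lambda_i\,\mathrm{dist}(\omega,\omega')\big)$$
is $\lambda_i$-Lipschitz everywhere and agrees with $Y_i$ on $\Gamma$. Both functions are bounded by a power of $d$, so their means differ negligibly. Therefore~\eqref{eq:azuma} still applies.

An inserted vertex changes its own term by at most $1$. It also removes an endpoint from the intervals of at most $2\ell_i$ neighbors, changing each of their terms by $O(1/\ell_i)$. Thus we may always take $\rho_i=O(1)$.

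Let $W_k=L^5\sqrt k$. If $t_i>k+W_k$, then $a_i(v)\ge k$ for all $v$ by $(T_1)$, and $Y_i=0$. In the rounds with $|t_i-k|\le W_k$ we choose $O(W_k\mu)$ vertices in total, so their fluctuation is $O(\sqrt{L^3W_k\mu})=o(\Delta_k)$. The same computation with $2W$ in place of $W_k$ proves $(F_2)$.

It remains to treat the rounds with $t_i<k-W_k$, for $X=V$; in these rounds $Q_i=0$ and $\ell_i\ge W_k$. Put $w_k=L^2\sqrt k$ and $f=(k-t_i)/\ell_i$. During the insertions, the interval of every unchosen vertex has its endpoints within $2w_k$ of $t_i$ and $d-t_i$. So it contains $k-1$ and $k$, its length is $\ell_i+O(w_k)$, and the term of the vertex is $f+O(w_k/\ell_i)$.

Up to $O(w_k/\ell_i)$, inserting a low vertex therefore raises its own term by $1-f$ and the sum of the terms of its neighbors by $f$. Inserting a high vertex lowers these by $f$ and $1-f$, respectively. Hence for the function $Y_i-\sigma_i$ we may take $\rho_i=O(w_k/\ell_i)$. Over these rounds $s\sum_i\ell_i^{-2}=O(\mu/W_k)$, so the fluctuation of $Y_i-\sigma_i$ is $O(\sqrt{L^3w_k^2\mu/W_k})=o(\Delta_k)$.

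Finally, there are $O(k/\theta)$ such rounds, and in each of them $\E_i\sigma_i=0$ and $|\sigma_i|\le L$. So the sum of these $\sigma_i$ is very likely $O(L\sqrt{Lk/\theta})=o(\Delta_k)$. This proves $(F_1)$.

\bigskip\noindent
{\bf Stage 4: The remaining statements.}\quad
By~\eqref{eq:total} and $(F_1)$, we have $\Phi_r^k(V)=k\mu+o(\mu/L^8+\Delta_k)$. This quantity differs from $M(H,k)$ by at most $|B|+|U_r|$, and $|U_r|\le2d^{1/10}\mu$. So $(i)$ holds for $k\le d/2+1$, and Observation~\ref{obs:compl} gives the other values of $k$.

Let $k\le K$. Typical vertices of $U_r$ have $a_r(v)\ge k$, so the difference above is at most $|B|$, and
\begin{equation}\label{eq:twosided}
M(H,k)=k\mu+o(\mu/L^8+\Delta_k).
\end{equation}
This gives the upper bound in $(ii)$. Typical $(k-1)$-vertices are low and lie outside $U_r$. Hence $\sum_iQ_i\ge m(H,k-1)-|B|\ge\mu-o(\mu+\Delta_k)$ by~\eqref{eq:twosided}. Now~\eqref{eq:gain} and $(F_1)$ yield
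$$M(H,k)-k\mu\ge L^{-21}\sum_{i<r}Q_i-o(\Delta_k)\ge\mu/L^{22}-\Delta_k.$$

For $(v)$, recall that $\Delta_d\le2\mu/L^{23}$, so there are $(1+o(1))\mu$ $j$-vertices. Let $i_0$ be the first index with $t_{i_0}\ge k-W$, and put
$$A=\{v\notin U_{i_0}:y(v)=j\},\qquad X=N(A)\cap U_{i_0}.$$
As $t_{i_0}\ge j+2W$, all typical $j$-vertices belong to $A$. Each vertex of $A\setminus B$ has at least $\ell_{i_0}/2$ neighbors in $X$, all of them typical. By $(T_4)$, the set $X$ thus has at least $\mu\ell_{i_0}/(4L^2)$ typical vertices. At the index $i_0$, the interval of each of them contains $k$ and has at most $2\ell_{i_0}$ integers. Therefore
$$\Phi_{i_0}^{k+1}(X)-\Phi_{i_0}^k(X)\ge\mu/(8L^2).$$
By~\eqref{eq:total} and $(F_2)$, this difference changes by $o(\mu/L^2)$ up to the index $r$, where it counts the $k$-vertices in $X$ with an error of at most $|B|$. So $G-B$ has at least $\mu/(10L^2)$ edges between $j$-vertices and $k$-vertices. By $(T_4)$ they form a bipartite graph of maximum degree at most $L^2$, which has a matching of size at least $\mu/(10L^4)\ge\mu/L^5$.
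\end{proof}

\subsection{Sparse graphs}

If $\mu\ge L^{60}\sqrt d$, then the surplus in Lemma~\ref{lem:surplus} exceeds all the fluctuations, and we can remove it exactly.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We have $\mu\ge L^{60}\sqrt d$ and $n_k=(1+o(1))\mu$ for all $k$. Take $H$ and $B$ from Lemma~\ref{lem:surplus}, and for $1\le k\le d$ put
$$x_k=M(H,k)-\sum_{j<k}n_j.$$
We modify $H$ until all $x_k$ vanish. Raising a degree from $k-1$ to $k$ decreases $x_k$ by $1$ and affects no other $x_j$. By Lemma~\ref{lem:surplus}$(i)$, $(ii)$ and Observation~\ref{obs:compl}, initially $|x_k|\le4d^{1/10}\mu$ for all $k$, and
$$x_k,\ -x_{d+1-k}\in\left[\frac\mu{2L^{22}},\frac{2\mu}{L^8}\right]\qquad\text{for }k\le K.$$
In what follows, $k$-vertices are those of the original subgraph $H$.

\bigskip\noindent
{\bf Stage 1: Correcting the central degrees.}\quad
Call a vertex \emph{central} if its degree lies in $[K,d-K]$. We give the central vertices new degrees in the same range. The value $K$ is to be used $n_K-x_K$ times, the value $d-K$ is to be used $n_{d-K}+x_{d+1-K}$ times, and each value $j$ in between $n_j$ times. These numbers are all $(1+o(1))\mu$, and they sum to the number of central vertices.

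The $o(\mu)$ central vertices in $B\cup N(B)$ keep their degrees. The other central vertices, sorted by degree, receive the remaining values in nondecreasing order. If one of them goes from $j$ to $j'>j$, then all those receiving the values $j+1,\dots,j'-1$ had degree at most $j$, so $(j'-j-1)\mu/2\le x_{j+1}$. The same reasoning applies to decreases. Hence no degree has to change by more than $9d^{1/10}$.

Let $S$ be the set of vertices outside $B$ with degree in $[d/10,d/3]$. By Lemma~\ref{lem:surplus}$(iii)$ and $(iv)$, a central vertex whose degree has to increase has at least $d/5$ neighbors in $S$, and none of the edges to them is in $H$. Divide its required increase equally among these edges. A vertex of $S$ has at most $4W$ central neighbors, so it receives at most $180Wd^{-9/10}\le d^{-1/3}$ in total. For each $k$, the $k$-vertices of $S$ together receive at most $2\mu d^{-1/3}$.

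By the integrality of flows, we can realize all increases by adding edges so that each vertex of $S$ is used at most once and, for each $k$, at most $\lceil2\mu d^{-1/3}\rceil$ $k$-vertices of $S$ are used. The decreases are realized symmetrically, by deleting edges to vertices with degree in $[2d/3,9d/10]$. Now $x_k=0$ for $K<k\le d-K$, and every other $x_k$ has changed by $o(\mu/L^{22})$.

\bigskip\noindent
{\bf Stage 2: Correcting the parity.}\quad
The sum $\sum_kx_k=\sum_kkn_k-2|E(H)|$ is even. If $\sum_{k\le K}x_k$ is odd, take an edge of $G$ between a vertex of $S$ and a vertex of original degree in $[2d/3,9d/10]$; it exists by Lemma~\ref{lem:surplus}$(iii)$. Delete it if it is present, and add it otherwise. In either case, both $\sum_{k\le K}x_k$ and $\sum_{k>d-K}x_k$ are now even.

\bigskip\noindent
{\bf Stage 3: Removing the surplus.}\quad
We have $\mu/(3L^{22})\le x_k\le3\mu/L^8$ for $k\le K$. List the numbers $1,\dots,K$ in nondecreasing order, with each $k$ repeated $x_k$ times, and let $2q$ be the length of the list. For $1\le i\le q$, pair the $i$-th entry with the $(q+i)$-th one. Paired entries differ by at least
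$$\frac{qL^8}{3\mu}-1\ge\frac K{18L^{14}}-1>3W.$$
For each pair $(j,k)$ in turn, add an edge of $G-B$ joining a $(j-1)$-vertex and a $(k-1)$-vertex, neither of which has been touched so far. At most $4\mu/L^8$ vertices of either kind are ever touched, so Lemma~\ref{lem:surplus}$(v)$ provides such an edge, and by $(iv)$ it is not yet present. This makes $x_k=0$ for all $k\le K$. The same procedure in the complement makes $x_k=0$ for all $k>d-K$, which proves the first assertion.

\bigskip
For the second assertion, let $n_k=\lfloor(k+1)\mu\rfloor-\lfloor k\mu\rfloor$. If $\mu$ is not an integer, then two consecutive terms differ by $1$, and exchanging them changes the parity of $\sum_kkn_k$ if necessary. If $\mu$ is an integer, then $\sum_kkn_k=\mu d(d+1)/2$ is odd only when $\mu$ and $\lceil d/2\rceil$ are both odd.
\end{proof}

In the exceptional case we may replace $n_0,n_1$ by $\mu-1,\mu+1$. Hence Theorem~\ref{thm:main} holds whenever $\mu>d^{3/5}$.

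\subsection{Dense graphs}

From now on $\mu\le d^{3/5}$, and we set
$$\varepsilon=d^{-1/20},\qquad\zeta=d^{-1/25},\qquad\eta=d^{-1/100}.$$
Here it suffices to have a surplus with respect to the smaller frequency $\mu-\varepsilon$.

\begin{lemma}\label{lem:dense}
If $\mu\le d^{3/5}$, then $G$ has a spanning subgraph $H$ such that:
\begin{enumerate}[(i)]
\item both $M(H,k)$ and $M(\overline H,k)$ are at least $\lfloor k(\mu-\varepsilon)\rfloor$ for $1\le k\le d/4$;
\item $|M(H,k)-k\mu|\le\varepsilon d$ for $1\le k\le d$;
\item $H$ is spread at every vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
We distinguish two cases.

\bigskip\noindent
{\bf Case 1.} $\mu\ge d^{1/10}$.\quad
Take $H$ from Lemma~\ref{lem:surplus}. The set $B$ is empty, so $(ii)$ and $(iii)$ are immediate. For $g=\mu/L^{22}$, the sum $g+\varepsilon k$ is at least $g^{3/4}(\varepsilon k)^{1/4}$ and at least $(g\varepsilon k)^{1/2}$. As $\varepsilon\mu\ge d^{1/20}$, this shows that $\Delta_k=o(g+\varepsilon k)$. So $(i)$ follows from Lemma~\ref{lem:surplus}$(ii)$.

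\bigskip\noindent
{\bf Case 2.} $\mu<d^{1/10}$.\quad
Let $q=\lfloor\sqrt d\rfloor$. Choose $2q$ distinct vertices one by one, calling them low and high alternately. Each time, take an unchosen vertex with the fewest chosen neighbors of the opposite type. By averaging, the $j$-th vertex of either type has at most $jd/(n-2q)<j/(\mu-\varepsilon)$ such neighbors when it is chosen. An edge meeting a chosen vertex belongs to $H$ if and only if the end chosen first is high. The unchosen vertices $v$ receive independent uniform $x_v\in[0,1]$, and an edge $uv$ between them belongs to $H$ if and only if $x_u+x_v>1$.

Let $a(v)$ be the number of high neighbors of an unchosen vertex $v$. Given $x_v$, the variable $d_H(v)-a(v)$ is binomial, with between $d-2q$ and $d$ trials and success probability $x_v$. So very likely all unchosen $v$ satisfy
$$d_H(v)\le a(v)+dx_v+L\sqrt{dx_v+1}\qquad\text{and}\qquad d_H(v)=dx_v+O(L\sqrt d).$$
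The second estimate and Chernoff's inequality for the numbers $x_v$ give $(iii)$. They also give $M(H,k)=k\mu+O(\mu L\sqrt d)$, and hence $(ii)$.

If $k(\mu-\varepsilon)\le q$, then the first $\lfloor k(\mu-\varepsilon)\rfloor$ low vertices have degree less than $k$. Otherwise all $q$ low vertices do, and $k\ge d^{2/5}/2$. Every unchosen $v$ with $a(v)+dx_v<k-2L\sqrt k$ has degree less than $k$ as well. These events are independent, and since $\sum_va(v)\le qd$, the expected number of them is at least
$$\frac{(n-2q)(k-2L\sqrt k)}d-q\ge k\mu-q-O(\mu L\sqrt k).$$
Thus very likely $M(H,k)\ge k\mu-O(\mu L\sqrt k)\ge k(\mu-\varepsilon)$. The same argument applies to $\overline H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\mu\le d^{3/5}$. Take $H$ from Lemma~\ref{lem:dense} and let $D=\zeta d/\mu$, so that $d^{1/3}\le D=o(d)$. We prescribe all degrees outside a small set $Z$, and then give the vertices of $Z$ pairwise distinct degrees for which there is still room.

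\bigskip\noindent
{\bf Stage 1: Choosing $Z$.}\quad
Put each vertex with degree in $[d/10,9d/10]$ into $Z$ independently with probability $\zeta/\mu$. By Lemma~\ref{lem:dense}$(iii)$, every vertex has $d/5\pm W$ neighbors with degree outside this interval. By Lemma~\ref{lem:dense}$(ii)$ and Chernoff's inequality, we can therefore fix $Z$ such that:
\begin{itemize}
\item[$(Z_1)$] every vertex has $(\frac45+o(1))D$ neighbors in $Z$;
\item[$(Z_2)$] every $v$ with $d_H(v)\ge\frac6{25}d$ is joined to $Z$ by at least $D/30$ edges of $H$, and the same holds for $\overline H$;
\item[$(Z_3)$] for every $k$, the number of $z\in Z$ with $d_H(z)<k$ is $\zeta\,\big|[0,k]\cap[\frac d{10},\frac{9d}{10}]\big|+o(\varepsilon d)$.
\end{itemize}

\bigskip\noindent
{\bf Stage 2: Prescribing the degrees outside $Z$.}\quad
Let $k_0=\lfloor d/4\rfloor$ and $\psi(k)=(\mu-2\varepsilon)k-\zeta(k-d/10)_+$. Define
\begin{align*}
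n_k=n_{d-k}&=\lfloor\psi(k+1)\rfloor-\lfloor\psi(k)\rfloor&&\text{for }0\le k<k_0,\\
n_{k_0+j}&=\lfloor(j+1)\nu\rfloor-\lfloor j\nu\rfloor&&\text{for }0\le j\le d-2k_0,
\end{align*}
where $\nu=(n-|Z|-2\lfloor\psi(k_0)\rfloor)/(d+1-2k_0)$. Then $\sum_kn_k=n-|Z|$, and $\nu=\mu-\zeta+O(\varepsilon)$ by $(Z_3)$. Hence
\begin{equation}\label{eq:nk}
\mu-1-2\zeta<n_k<\mu+1,
\end{equation}
and any $j$ consecutive terms $n_k$ sum to at most $j\mu+3$.

Let $M'(k)$ be the number of $v\notin Z$ with $d_H(v)<k$. By Lemma~\ref{lem:dense} and $(Z_3)$,
\begin{equation}\label{eq:compare}
\sum_{j<k}n_j=M'(k)+O(\varepsilon d)\ \text{ for all }k,\qquad\sum_{j<k}n_j\le M'(k)\ \text{ for }k\le k_0.
\end{equation}
Indeed, $M'(k)=M(H,k)$ for $k\le d/10$, while for $d/300\le k\le k_0$ the inequality holds with a margin of $\Omega(\varepsilon d)$. The symmetric inequality holds for the largest degrees.

Let $P=\lceil10/\eta\rceil$. Call $k$ \emph{reserved} if $k\equiv0$ or $1\pmod P$ and $\frac d{200}\le k\le\frac{199d}{200}$. In each group $n_{jP},\dots,n_{jP+P-1}$, at least two terms are at most $\mu+\eta$, since otherwise the sum would exceed $(P-1)(\mu+\eta)+\mu-2>P\mu+3$. Permute the terms within each group containing a reserved index so that
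\begin{equation}\label{eq:reserved}
n_k\le\mu+\eta\qquad\text{for every reserved }k.
\end{equation}
The sums $\sum_{j<k}n_j$ change by $O(P)=o(\varepsilon d)$, and only for $\frac d{250}\le k\le\frac{249d}{250}$. So~\eqref{eq:nk}, \eqref{eq:compare}, and the symmetric inequality remain valid.

Sort $V\setminus Z$ by degree in $H$ and assign targets $y(v)$ in nondecreasing order, using each value $k$ exactly $n_k$ times. Any $j$ consecutive values are used at least $j\mu/2-O(P)$ times, so~\eqref{eq:compare} gives
$$|y(v)-d_H(v)|=O(\varepsilon d/\mu)=o(D).$$
It also gives $y(v)\ge d_H(v)$ if $d_H(v)<\frac6{25}d$, and symmetrically $y(v)\le d_H(v)$ if $d_H(v)>\frac{19}{25}d$.

We keep the edges of $H-Z$. To reach its target, a vertex $v\notin Z$ then needs the fraction
$$\alpha_v=\frac{y(v)-d_{H-Z}(v)}{|N(v)\cap Z|}$$
of its edges to $Z$. Let $S$ be the set of $v\notin Z$ with $\frac6{25}d\le d_H(v)\le\frac{19}{25}d$. By $(Z_1)$ and $(Z_2)$, we have $\alpha_v\in[0,1]$ for all $v\notin Z$, and $\alpha_v\in[\frac1{30},\frac{29}{30}]$ for $v\in S$. By Lemma~\ref{lem:dense}$(iii)$ and $(Z_1)$, every vertex has at least $d/2$ neighbors in $S$.

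\bigskip\noindent
{\bf Stage 3: Choosing the edges between $V\setminus Z$ and $Z$.}\quad
Take independent uniform $\xi_z\in[0,\frac1{60}]$ for $z\in Z$, and let $\bar\xi_v$ be their average over $N(v)\cap Z$. Give an edge $vz$ with $v\notin Z$ and $z\in Z$ the weight $\alpha_v+\xi_z-\bar\xi_v$ if $v\in S$, and the weight $\alpha_v$ otherwise. All weights lie in $[0,1]$, and those at $v$ sum to $y(v)-d_{H-Z}(v)$. The sum $x_z$ of the weights at $z$ lies in $[\frac d{120},\frac{119d}{120}]$.

Cover $[0,d]$ by at most $d$ consecutive intervals of length $\eta^{-2}$. Fix one of them and $100$ vertices of $Z$, and condition on the variables of all other vertices. The $100$ sums $x_z$ form an affine function of the $100$ remaining variables. Its matrix has diagonal entries at least $d/2-2d/D$, and its other entries are at most $2d/D$ in absolute value. So it stretches distances in the maximum norm by a factor of at least $d/3$. Hence all $100$ sums fall into the fixed interval with probability at most $(180\eta^{-2}/d)^{100}$. As $|Z|\le\zeta d$ and
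$$d\,(180\zeta\eta^{-2})^{100}=O(1/d),$$
we can fix the variables so that each of the intervals contains $x_z$ for fewer than $100$ vertices $z$.

The weighted edges form a bipartite graph. By the integrality of flows, it has a subgraph $H_1$ in which each $v\notin Z$ has degree $y(v)-d_{H-Z}(v)$ and each $z\in Z$ has degree $\lfloor x_z\rfloor$ or $\lceil x_z\rceil$.

\bigskip\noindent
{\bf Stage 4: Choosing the edges inside $Z$.}\quad
Let $q=P\lfloor D/(10P)\rfloor$. By $(Z_1)$, all degrees of $G[Z]$ lie between $6q$ and $D$. Call two vertices of $Z$ \emph{close} if their degrees in $H_1$ differ by at most $D$. By Stage~3, each vertex is close to $O(\eta^2D)=o(q/P)$ others. So we can greedily assign to each $z\in Z$ a number $\rho_z\in\{0,P,2P,\dots,q-P\}$, with different numbers for close vertices.

Both ranges in Theorem~\ref{thm:ADR} have length at least $q$ for $F=G[Z]$, so they contain every residue modulo $q$. Hence $G[Z]$ has a spanning subgraph $H_2$ with
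$$d_{H_1}(z)+d_{H_2}(z)\equiv\rho_z\ \text{ or }\ \rho_z+1\pmod q\qquad\text{for all }z\in Z.$$

Let $H^*=(H-Z)\cup H_1\cup H_2$. Each $v\notin Z$ has degree $y(v)$ in $H^*$, and each $z\in Z$ has a reserved degree. The degrees in $Z$ are pairwise distinct: close vertices have different residues modulo $q$, and for the other pairs $H_2$ cannot make up the difference. Thus $m(H^*,k)\in\{n_k,n_k+1\}$, and the second value occurs only for reserved $k$. By~\eqref{eq:nk} and~\eqref{eq:reserved}, we obtain $|m(H^*,k)-\mu|\le1+\eta$ for all $k$.
\end{proof}

\section{Concluding remarks}

Conjecture~\ref{conj:AW} is trivial for $d\le1$. For $2\le d<d_0$ and large $n$ it follows from Theorem~\ref{thm:CTW}, and for $d\ge d_0$ from Theorem~\ref{thm:main}. This gives the following.

\begin{corollary}
Conjecture~\ref{conj:AW} holds for all regular graphs of sufficiently large order. In particular, there is an absolute constant $C$ such that each $d$-regular graph of order $n$ has a spanning subgraph $H$ with $|m(H,k)-\frac n{d+1}|\le C$ for all $0\le k\le d$.
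\end{corollary}

We have not optimized the exponents. The value of $d_0$ given by the proof is far too large for the remaining graphs to be checked directly, so the conjecture in its literal form stays open.

Lu\v{z}ar, Przyby{\l}o, and Sot\'ak~\cite{LPS} conjectured that the analogue of Theorem~\ref{thm:LPS}, adjusted for parity, holds for each $d$ with a finite family of exceptions. Finiteness follows from~\cite{CTW}. Theorem~\ref{thm:exact} shows that, for large $d$, every exception has fewer than $d^{3/2}\log^{121}d$ vertices. Theorem~\ref{thm:main} restricts the exceptions further: if $\frac n{d+1}$ is at distance more than $d^{-1/100}$ from every integer, then its floor and its ceiling are the only frequencies that the theorem allows.

Some exceptions exist for every $d\ge3$ with $\lceil d/2\rceil$ even, as $K_{d+1}$ shows. Moreover, Ma and Xie~\cite{MX} remark that $K_{d,d}$ forces a deviation larger than $1$ for odd $d\ge3$, so the term $d^{-1/100}$ in Theorem~\ref{thm:main} cannot simply be deleted. It would be interesting to decide whether all exceptional graphs have $O(d)$ vertices.

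\end{document}
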